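# Time-one maps of Anosov flows are $C^1$-limits of structurally stable diffeomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the time-one map of every Anosov flow, in any dimension, is a $C^1$-limit of non-transitive, structurally stable Axiom A diffeomorphisms. This solves a 1974 problem of Palis and Pugh in the $C^1$ topology. The same holds for every partially hyperbolic diffeomorphism with one-dimensional neutral center, so no such map is $C^1$-robustly transitive. Moreover, every connected component of the space of partially hyperbolic diffeomorphisms with one-dimensional center contains a non-transitive structurally stable map.

## 1. Introduction

Let $M$ be a closed connected manifold of dimension $d$. Let $\mathrm{PH}(M)$ be the open set of partially hyperbolic $C^1$ diffeomorphisms with splitting $TM=E^u\oplus E^s\oplus E^c$ of dimensions $u\ge1$, $s\ge1$ and $1$. By [G], each $f\in\mathrm{PH}(M)$ has an *adapted metric*. This is a continuous Riemannian metric making the three bundles orthogonal and such that, with $a(p)=\|Df|E^c_p\|$ and some $\lambda<1$,
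$$\|Df|E^s_p\|\le\lambda^2\min(1,a(p)),\qquad \|(Df|E^u_p)^{-1}\|\le\lambda^2\min(1,1/a(p)).\tag{1}$$
We call a diffeomorphism *AS* if it satisfies Axiom A and strong transversality. AS diffeomorphisms are structurally stable [R].

### Questions and previous results

Palis and Pugh [PP, Problem 20] asked whether the time-one map of an Anosov flow can be approximated by Axiom A diffeomorphisms. A related question of F. Rodriguez Hertz, which motivates the work of Bonatti and Zhang [BZ], asks whether a partially hyperbolic diffeomorphism with isometric center can be robustly transitive. The basic case is the time-one map of the geodesic flow of a negatively curved surface. See [TZ, §1] for the history. The best previous results are these.

* Axiom A approximation is possible for suspension flows with constant roof [PP].
* Time-one maps of transitive Anosov flows are limits of robustly transitive diffeomorphisms (Bonatti–Díaz [BD]).
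* Every transitive Anosov flow in dimension three is orbit equivalent to a flow $\varphi$ admitting an AS map of the form $p\mapsto\varphi_{\tau(p)}(p)$ (Bonatti–Guelman [BG]). This does not give approximation of the time-one map.
* Partially hyperbolic automorphisms of three-dimensional Heisenberg nilmanifolds are $C^1$-limits of AS maps (Shi [S]).
* For large $r$, the time-one map of a generic volume-preserving Anosov flow in dimension three is $C^r$-robustly transitive, and is not a $C^r$-limit of Axiom A maps (Tsujii–Zhang [TZ]).

### New results

In the $C^1$ topology the answer is the opposite of that in [TZ], for all flows.

**Theorem 1.** *The time-one map of any Anosov flow on $M$ is a $C^1$-limit of non-transitive AS diffeomorphisms.*

**Theorem 2.** *The same holds for every $f\in\mathrm{PH}(M)$ whose center Lyapunov exponent vanishes for all ergodic measures. This includes every $f$ whose center is isometric, neutral, or topologically neutral in the sense of [BZ]. In particular, no such $f$ is $C^1$-robustly transitive.*

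**Theorem 3.** *Every $f\in\mathrm{PH}(M)$ is a $C^0$-limit of non-transitive AS diffeomorphisms lying in its own path component of $\mathrm{PH}(M)$.*

The case of isometric center of higher dimension is not treated here.

Theorem 3 gives a negative answer to the question whether all partially hyperbolic diffeomorphisms of $\mathbb T^3$ isotopic to an Anosov map are transitive ([P], [HS, Question 1.1]). The introduction of [CP] quotes, from a work I have not seen, the assertion that these maps are always chain transitive, and deduces its Corollary D from it. Theorem 3 contradicts that assertion and that corollary, though not Theorems A–C of [CP]. For this reason §2 contains a short direct counterexample on $\mathbb T^3$, which can be checked independently of the rest of the paper.

All three theorems follow from one statement. Let $\Delta_p(t)$ be the linear map of $T_pM$ that multiplies $E^c_p$ by $t$ and is the identity on $E^u_p\oplus E^s_p$. We compare points and derivatives using a fixed smooth embedding of $M$ in a Euclidean space.

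**Main Theorem.** *Let $f\in\mathrm{PH}(M)$, fix an adapted metric, and let $\varepsilon>0$. There is a diffeomorphism $g$ such that:*

1. *$g$ is AS and has basic sets of stable dimensions $s$ and $s+1$. In particular it has a proper attractor and is not transitive.*
2. *$g$ is joined to $f$ by a path in $\mathrm{PH}(M)$.*
3. *$g$ is $\varepsilon$-close to $f$ in the $C^0$ distance. At each $p$, $Dg_p$ is $\varepsilon$-close to $Df_p\circ\Delta_p(t)$ for some $t>0$ with $|\log t|\le|\log a(p)|+3\varepsilon$.*

We will verify the AS property through the following criterion.

**Mañé's criterion** ([M]; see also [PT]). *A $C^1$ diffeomorphism $g$ is AS if and only if $T_pM=B^+(p)+B^-(p)$ for every $p$, where $B^\pm(p)=\{v:|Dg^nv|\to0\text{ as }n\to\pm\infty\}$.*

### Method

We cover a set with long return time by tiny "lenses", and push each lens along the center onto its top. The bottoms of the lenses are chosen to avoid the forward images of the tops. An orbit that has been compressed once is then never stretched again (§§3–5).

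This perturbation has a huge center derivative. In §6 an averaging argument removes that defect and keeps the hyperbolicity.

The marker lemma in §3 is a scale-uniform version of the topological towers of Bonatti–Crovisier [BC]. The averaging adapts the Lipschitz conjugation argument of Deroin–Kleptsyn–Navas [DKN]. The picture of an attractor and a repeller interlaced along the center comes from [BG, S].

## 2. Lenses, and an example on $\mathbb T^3$

Use coordinates $(x,y,z)\in\mathbb R^u\times\mathbb R^s\times\mathbb R$, and call $z$ vertical. Given a center $(x_\alpha,y_\alpha,z_\alpha)$, put
$$t_\alpha(x)=z_\alpha+5-|x-x_\alpha|,\qquad b^*_\alpha(y)=z_\alpha-5+|y-y_\alpha|.$$
Let $b_\alpha(y)$ be a Lipschitz function with $b_\alpha^*\le b_\alpha\le b^*_\alpha+2$. The *lens* $\alpha$ is the set $\{b_\alpha(y)<z<t_\alpha(x)\}$. Its *top* and *bottom* are the graphs of $t_\alpha$ and $b_\alpha$ over $\{|x-x_\alpha|\le10,\ |y-y_\alpha|\le10\}$.

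The lens lies over the interior of this domain and has height at most $10$. It contains every point whose three components are each within $1$ of those of its center. The top does not depend on the choice of $b_\alpha$.

For a locally finite family of lenses and $0<\sigma<1<S$, define
$$\Psi(x,y,z)=\max\Big\{z,\ \max_\alpha\min\big(t_\alpha+\sigma(z-t_\alpha),\ b_\alpha+S(z-b_\alpha)\big)\Big\}.\tag{2}$$
The term indexed by $\alpha$ exceeds $z$ exactly on the lens $\alpha$. Hence $\Psi$ is locally Lipschitz, $0\le\Psi-z\le10$, and every point satisfies one of the following.

* **(I)** It lies in no lens, and $\Psi=z$.
* **(II)** It lies in a lens $\alpha$ with $\Psi=t_\alpha+\sigma(z-t_\alpha)$. Then $(x,y,\Psi)$ is at most $10\sigma$ below the top of $\alpha$.
* **(III)** It lies in a lens $\alpha$ with $\Psi=b_\alpha+S(z-b_\alpha)$. Then it is at most $10/S$ above the bottom of $\alpha$.

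Almost everywhere on these three sets, $\partial_z\Psi$ equals $1$, $\sigma$ and $S$ respectively.

**Proposition 4.** *Let $B\in SL(3,\mathbb Z)$ have eigenvalues $0<\lambda_s<1<\lambda_c<\lambda_u$. For large $n$, there are a smooth partially hyperbolic $g$ isotopic to $B^n$ and a compact set $\emptyset\ne U\subsetneq\mathbb T^3$ with $g(U)\subset\operatorname{int}U$.*

*Proof.* Use eigencoordinates $(x,y,z)$ for $(\lambda_u,\lambda_s,\lambda_c)$, scaled so that nonzero lattice vectors are longer than $1000$. Choose a lattice-invariant, locally finite, $1/2$-dense set of centers. All further choices are lattice-equivariant.

Perturb the heights $z_\alpha$ slightly so that no three distinct tops contain points with equal $x$, equal $z$, and $y$-coordinates within $100$ of each other. This is possible because such a coincidence confines three independent heights to a null subset of $\mathbb R^3$. By compactness, the same holds with "equal" replaced by "sufficiently close".

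Fix $\alpha$, and let $C$ be the cube of half-side $11$ about its center. For each top $\beta$ whose image under $B^n$ meets $C$, let $I_\beta$ be the $y$-projection of that image. It has length $20\lambda_s^n$. Let $I'_\beta$ be the concentric closed interval of length $30\lambda_s^n$.

The $x$-width and $z$-width of $B^{-n}C$ tend to $0$. So, for large $n$, no three of the $I'_\beta$ have connected union. Each component of $\bigcup I'_\beta$ therefore involves at most two tops. The oscillation of $b^*_\alpha$ on the component tends to $0$ with $n$, and so does the oscillation of $z$ on each of these images within $C$.

On each component, add to $b^*_\alpha$ one of the constants $0,\frac12,1$, multiplied by a cutoff that is supported in the component and equals $1$ on its intervals $I_\beta$. We require vertical distance at least $1/5$ from the images. Each top rules out at most one of the three constants. We obtain $b_\alpha$ whose graph, within $C$, is at vertical distance at least $1/5$ from the $B^n$-images of all tops.

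Let $\theta=\lambda_c^{-n}/10$, and let $U$ be the set of points at vertical distance at most $\theta$ from a top. Its volume in $\mathbb T^3$ tends to $0$. Define $\Psi$ by (2) with $\sigma=\theta/20$ and $S=200$, and put $\psi=(x,y,\Psi)$.

At a point of $B^nU$, case (I) is impossible because the lenses cover. Case (III) is impossible because the point is at least $1/10$ above the bottom of any lens containing it. So (II) holds, and $\psi B^n(U)\subset\operatorname{int}U$.

Mollify $\Psi-z$ slightly. The inclusion persists, and $g=\psi B^n$ becomes a smooth diffeomorphism isotopic to $B^n$. It has the form $(\lambda_u^nx,\lambda_s^ny,F(x,y,z))$, with
$$\lambda_s^n<1/200\le\partial_zF\le200\lambda_c^n<\lambda_u^n$$
for large $n$. Its derivative is triangular on the invariant $xz$- and $yz$-planes, with uniformly separated diagonal entries. So $g$ is partially hyperbolic. ∎

## 3. Scales and markers

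We begin the proof of the Main Theorem. By the Kupka–Smale theorem we may assume that **all periodic points of $f$ are hyperbolic**. Indeed, a nearby map is joined to $f$ in $\mathrm{PH}(M)$, and has a nearby splitting and a nearby adapted metric. Fix $\Lambda\ge2$ bounding $\|Df^{\pm1}\|$.

### Rescaling

The construction depends on an integer $k\to\infty$. **All constants are independent of $k$. Assertions are made for $k$ large, and $o(1)$ is uniform as $k\to\infty$ with the constants fixed.**

Let $\delta=\delta_k\to0$ and $\eta=\delta/k$. Let $\operatorname{dist}$ be the distance defined by the norm $|(v^u+v^s)/\delta+v^c/\eta|$. Since the splitting is invariant and orthogonal, $f^{\pm1}$ are $\Lambda$-Lipschitz for $\operatorname{dist}$. In §§3–5, distances in $M$ refer to $\operatorname{dist}$. Throughout, a $\rho$-pseudo-orbit of a map $F$ is a sequence with $\operatorname{dist}(Fq_n,q_{n+1})\le\rho$.

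Using the exponential map of a fixed smooth metric, define charts
$$\phi_p(x,y,z)=\exp_p(\delta x+\delta y+\eta z),\qquad (x,y,z)\in E^u_p\times E^s_p\times E^c_p.$$
If $\delta_k\to0$ fast enough, the following hold on sets of bounded size.

* **(F1)** $\phi_p$ is $(1+o(1))$-bi-Lipschitz, and its image contains any ball of bounded radius about $p$.
* **(F2)** $\phi_{fp}^{-1}f\phi_p=Df_p+o(1)$.
* **(F3)** If $\operatorname{dist}(p,q)$ is bounded, then $\phi_q^{-1}\phi_p$ is $o(1)$-close to an affine isometry respecting the three factors.
* **(F4)** For each $n\ge1$ there is $C_n$ such that $\operatorname{dist}(q,\operatorname{Fix}f^n)\le C_n\operatorname{dist}(q,f^nq)$ whenever the right side is bounded. If $\operatorname{Fix}f^n=\emptyset$, this means that $\operatorname{dist}(q,f^nq)\to\infty$ uniformly.

To arrange this, fix $k$ and let $\delta\to0$. Uniform continuity of $Df$, of the splitting and of the metric gives (F1)–(F3) on balls of radius $k$, with error $1/k$. In (F4) the point $q$ tends to some $p\in\operatorname{Fix}f^n$. The map $Df^n_p-I$ is invertible and respects the splitting, so the norm of its inverse is unaffected by the rescaling. Choose $\delta_k$ small enough for all $n\le k$ and all bounds up to $k$.

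### Markers

**Lemma 5.** *For every $T\ge1$ there is $L$ with the following property. Let $P$ be the finite set of periodic points of period at most $L$. For every $R$ there is $R_1$ such that, for large $k$, some nonempty set $O\subset M$ satisfies:*

* **(M1)** *The $R$-neighborhood of $O$ is disjoint from $P$ and from its own first $T$ images.*
* **(M2)** *$O$ is a finite union of pieces of diameter at most $R_1$, at mutual distance at least $R$.*
* **(M3)** *Every $R$-pseudo-orbit $q_0,\dots,q_L$ of $f$ with $\operatorname{dist}(q_0,P)>R_1$ meets $O$.*

*Proof.* Work with $d'=\operatorname{dist}/A$, where $A$ is chosen at the end. The constants $K,L,C,\rho$ below do not depend on $A$. By (F1), an $r$-separated subset of a ball of bounded radius $r'\ge r$ has at most $(10r'/r)^d$ points.

*A discontinuous marker.* Take a maximal $1$-separated set $\{c_i\}$. Color the indices with $K=K(T,\Lambda,d)$ colors, so that $i\ne i'$ have different colors whenever $f^nB(c_i,2)$ meets $B(c_{i'},2)$ for some $|n|\le T$. Given radii $r_i\in[1,2]$, the *cells*
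$$B(c_i,r_i)\setminus\bigcup_{j<i}B(c_j,r_j)$$
partition $M$. Give each point the color of its cell.

Put $E_0=\emptyset$. Obtain $E_l$ from $E_{l-1}$ by adding all points $q$ of color $l$ with $f^nq\notin E_{l-1}$ for all $|n|\le T$. The set $E=E_K$ has three properties:

* Every $q$ has an iterate $f^nq\in E$ with $|n|\le T$.
* If $q,f^nq\in E$ and $0<n\le T$, then these two points have the same color, and hence lie in the same cell.
* Membership of $q$ in $E$ depends only on the cells of the points $f^nq$, $|n|\le KT$.

*Choosing the radii.* Put $L=(d+1)(2(K+1)T+2)$. Let $Z$ be the set of $q$ for which $q,fq,\dots,f^Lq$ are pairwise more than $10$ apart. Take $\rho>0$ with $2\Lambda^{2L}\rho\le1$, and a maximal $\rho$-separated set $Z'\subset Z$.

Choose the $r_i$ independently and uniformly. For $q\in Z'$, consider the bad event that at least $d+1$ times $n\in[0,L]$ satisfy
$$|d'(f^nq,c_i)-r_i|\le2\Lambda^L\rho\quad\text{for some }i.$$
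This event involves boundedly many radii, and different times involve different radii. So its probability is at most $C\rho^{d+1}$. It shares radii with at most $C\rho^{-d}$ other events.

The Lovász local lemma [AS] says that events of probability at most $p$, each mutually independent of all but at most $D$ others, can all be avoided if $ep(D+1)\le1$. Fix $\rho$ small enough for this, and choose radii avoiding all bad events.

*Conclusion.* For any $q\in Z$, all but at most $d$ times $n\in[0,L]$ are now *safe*, meaning that $B(f^nq,\Lambda^L\rho)$ lies in a single cell. There is thus a run of $2(K+1)T+1$ safe times. Within $T$ of its middle there is $n$ with $q'=f^nq\in E$.

Every $w\in B(q',\rho)$ visits the same cells as $q'$ for times $|j|\le KT$. Hence $w\in E$. For $1\le j\le T$, the point $f^jw$ lies in a different cell from $w$, so $f^jw\notin E$. Also $w\notin P$, since otherwise $d'(q,f^jq)\le2\Lambda^{2L}\rho$ for some $1\le j\le L$.

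Let $O$ be the $\rho/3$-neighborhood of the set of all these points $q'$, divided into pieces by the cells. Choose $A$ with $A\rho/3>(L+1)\Lambda^LR$. Then (M1) and (M2) hold for any $R_1\ge5A$, and every $R$-pseudo-orbit $q_0,\dots,q_L$ starting in $Z$ meets $O$. By (F4), $M\setminus Z$ lies within a bounded distance of $P$. This gives (M3), and shows that $O\neq\emptyset$. ∎

### Constants

Put
$$m=(25d)^d,\qquad Q=100md,\qquad\gamma=Q^{-s}/5,\qquad C_0=51m,$$
and fix $T$ with
$$250m\,\lambda^T/(1-\lambda)\le\gamma.\tag{3}$$
Lemma 5 gives $L$ and $P$. Write $P=P^-\sqcup P^+$, where the center is contracted on $P^-$ and expanded on $P^+$.

There are $C_P\ge1$ and $\chi<1$, depending only on $P$, with the following property. Let $R',\rho>0$ be constants, and let $q_0,\dots,q_\ell$ be a $\rho$-pseudo-orbit of $f$ with $\operatorname{dist}(q_n,f^np)\le R'$, where $p\in P$. Then the components of $v_n=\phi_{f^np}^{-1}(q_n)$ in the stable and unstable spaces of the hyperbolic point $f^np$ satisfy
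$$|v_n^{\rm st}|\le C_P(\chi^nR'+\rho),\qquad|v_n^{\rm un}|\le C_P(\chi^{\ell-n}R'+\rho).\tag{4}$$
Indeed, $|v_n|\le 2R'$ and $|v_{n+1}-Df\,v_n|\le3\rho$ by (F1) and (F2), and one sums geometric series.

Set $R=200\Lambda C_P$, and take $R_1$ and $O$ from Lemma 5. The distances between distinct points of $P$ tend to infinity with $k$. So (M3) gives a constant $R_2$ such that:

* **(M4)** If an $R$-pseudo-orbit of $f$ has at least $L+3$ terms, all outside $O$ except possibly the first and last, then it *follows* some $p\in P$. This means that $\operatorname{dist}(q_n,f^np)\le R_2$ for all its terms.

Define
$$\Sigma^u=\bigcup_{p\in P^-}\phi_p\{(x,0,0):|x|\le2R_2\},\qquad\Sigma^s=\bigcup_{p\in P^+}\phi_p\{(0,y,0):|y|\le2R_2\}.$$
Put $\kappa_0=\gamma/(2m)$, and fix $L_1\ge L+3$ with $C_P\chi^{L_1}R_2\le\kappa_0/8$.

## 4. Placing the lenses

### The tops

For each piece of $O$, choose a base point $p$ in it. Use the chart $\phi_p$, with orthonormal coordinates in each factor. Fix a bijection
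$$\omega:(\mathbb Z/Q)^s\to\{0,Q^{-s},\dots,1-Q^{-s}\}.$$
As lens centers take those points
$$\big(i/d,\ j/d,\ l+\omega(j\bmod Q)+\tau\big),\qquad(i,j,l)\in\mathbb Z^u\times\mathbb Z^s\times\mathbb Z,$$
that are within distance $2$ of the piece. The offset $\tau$ depends on the piece and is chosen below.

Whatever bottoms we choose, the lenses cover the $1/3$-neighborhood of $O$. All lenses, tops and bottoms lie within distance $20$ of $O$. For any $x$, at most $m$ indices $i$ satisfy $|x-i/d|\le11$.

By (F3), the points of $\Sigma^s$ within distance $100$ of the piece, if there are any, have $(x,z)$-coordinates $o(1)$-close to a single pair $(x_*,z_*)$. The numbers $t_\alpha(x_*)-\tau$ with $|x_*-x_\alpha|\le11$ lie in at most $m$ cosets of $5\gamma\mathbb Z$. So we can choose $\tau$ with $|t_\alpha(x_*)-z_*|\ge\gamma/m$ for all these $\alpha$. Since $t_\alpha$ is $1$-Lipschitz,
$$\text{every top is at distance at least }\kappa_0\text{ from }\Sigma^s.\tag{5}$$

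In a bounded region of any chart $\phi_q$, the tops have two properties.

* **(T1)** Two points of one top satisfy $|y-y'|\le21$ and $|z-z'|\le|x-x'|+o(1)$.
* **(T2)** There are no $m+1$ distinct tops containing points, one from each, that pairwise satisfy $|x-x'|\le\gamma$, $|z-z'|\le\gamma$ and $|y-y'|\le46m$.

Property (T1) follows from (F3). For (T2), the $m+1$ tops will belong to a single piece in our application, and we only claim it in that case. In the chart of that piece the three bounds become $2\gamma$, $2\gamma$ and $46m+1$. Two of the tops have the same index $i$. The heights of their centers differ by at most $4\gamma<Q^{-s}$, so $l=l'$ and $j\equiv j'\pmod Q$. But $|j-j'|/d\le46m+21<Q/d$. So $j=j'$, a contradiction.

### The bottoms

**Lemma 6.** *The functions $b_\alpha$ can be chosen with Lipschitz constants bounded independently of $k$, so that for some constant $\kappa_1>0$:*

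1. *every bottom is at distance at least $\kappa_0$ from $\Sigma^u$;*
2. *for $1\le n\le L_1$, the image under $f^{-n}$ of every bottom is at distance at least $\kappa_1$ from every top.*

*Proof.* We treat each lens $\alpha$ separately. Let $p$ be the base point of its piece. Let $X$ and $Y$ be the closed balls of radius $11$ about $x_\alpha$ and $y_\alpha$.

*Frames.* To view an object of $T_pM$ *in frame $n$* means to apply $Df_p^{-n}$ to it. We orient $E^c$ along the orbit by transport. The tops in frame $n$ are their preimages under $\phi_{f^{-n}p}$. Only bounded regions are involved, so by (F2) this describes the position of $f^{-n}$ of the object relative to the tops, up to $o(1)$.

Put
$$e_0=1,\qquad e_{n+1}=\lambda\min\big(1,1/a(f^{-n-1}p)\big)\,e_n.$$
Then $(\lambda/\Lambda)^n\le e_n\le\lambda^n$. For $n'\le n$, (1) gives:

* **(a)** In frame $n$, $X$ has diameter at most $22\lambda^ne_n$.
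* **(b)** A graph $z=\zeta(y)$ with Lipschitz constant $e_{n'}$ in frame $n'$ has Lipschitz constant at most $\lambda^{n-n'}e_n$ in frame $n$.
* **(c)** A vertical segment of length $e_n$ in frame $n$ has length at most $\lambda^{n-n'}e_{n'}$ in frame $n'$.

*The induction.* The points of $\Sigma^u$ near the piece, if any, have $(y,z)$-coordinates $o(1)$-close to a single pair $(y_*,z_*)$. Choose $b^{(0)}\in\{b_\alpha^*,b_\alpha^*+1\}$ with $|b^{(0)}(y_*)-z_*|\ge1/2$.

We construct $b^{(n)}=b^{(n-1)}+\zeta_n$ for $n=1,\dots,L_1$. Call $y\in Y$ *exposed at stage $n$* if, in frame $n$, the point $(x_\alpha,y,b^{(n-1)}(y))$ is within $100$ of a top. We require:

* $\zeta_n=0$ for $n\le T$.
* In frame $n$, $0\le\zeta_n\le C_0e_n$ and $\operatorname{Lip}\zeta_n\le C_0e_n$.
* $\zeta_n$ vanishes near every $y\in Y$ that is not exposed at stage $n$.

By (c) and (3), the sum of all corrections is at most $1/20$ in frame $0$. Likewise, the sum of the corrections from any stage $n'$ on is at most $1/20$ in frame $n'$.

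Suppose the stages before $n$ are done. Then (M1) has two consequences. First, in frames $1,\dots,T$ the graph over $X\times Y$ is more than $100$ away from all tops, so nothing is exposed at those stages. Second, if $y$ is exposed at stage $n$, it was not exposed at any stage $n'\in[n-T,n)$. Otherwise the point $\phi_p(x_\alpha,y,b^{(n-1)}(y))$ would have both its $f^{-n}$-image and its $f^{-n'}$-image in the $R$-neighborhood of $O$.

Therefore, by (b) and (3), near a point exposed at stage $n$ the Lipschitz constant of $b^{(n-1)}$ in frame $n$ is at most
$$\Big(\lambda^n+C_0\sum_{j>T}\lambda^j\Big)e_n\le e_n.\tag{6}$$

*Stage $n>T$.* Work in frame $n$, and write $e=e_n$ and $b=b^{(n-1)}$. The set $Y$ is convex, and $X$ has diameter at most $e$.

Call a top $\beta$ *active* if it contains a point $(x_\beta,y_\beta,z_\beta)$ over $X\times Y$ with $|z_\beta-b(y_\beta)|\le2C_0e$. Fix one such point. By (T1), all points of this top over $X\times Y$ satisfy
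$$|y-y_\beta|\le21,\qquad|z-z_\beta|\le2e.\tag{7}$$

A point $y\in Y$ with $|y-y_\beta|\le23$ is exposed as long as $|b(y)-b(y_\beta)|\le1$. Apply (6) along segments from $y_\beta$, and note that $23e<1$. It follows that all of $Y\cap\overline B(y_\beta,23)$ is exposed, and that $b$ is $e$-Lipschitz there.

Join two active tops if $|y_\beta-y_{\beta'}|\le46$. In that case $|b(y_\beta)-b(y_{\beta'})|\le46e$. Joined tops are within distance $50$ of each other, so they belong to the same piece by (M2).

Each connected component of the resulting graph has at most $m$ members. Otherwise it contains a connected set of $m+1$ members. Their chosen points differ by at most $e$ in $x$, by at most $46m$ in $y$, and by at most $(46m+4C_0)e=250me\le\gamma$ in $z$. This contradicts (T2).

For each component $\mathcal C$, choose $t_{\mathcal C}\in[0,C_0e]$ such that
$$|b(y_\beta)+t_{\mathcal C}-z_\beta|\ge25e\quad\text{for all }\beta\in\mathcal C.$$
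This is possible because the excluded values have measure at most $50me$. Put
$$\zeta_n(y)=\sum_{\mathcal C}t_{\mathcal C}\,\max\Big(0,\min\big(1,\ 22-\min_{\beta\in\mathcal C}|y-y_\beta|\big)\Big).$$
The summands have disjoint supports, so $\zeta_n$ meets the requirements. By (7), over $X\times Y$ the graph of $b^{(n)}$ is at vertical distance at least $(25-21-2)e=2e$ from every active top. It is at vertical distance at least $C_0e$ from every other top.

*Persistence.* Put $b_\alpha=b^{(L_1)}$, and let $T<n\le L_1$. If $y$ is exposed at stage $n$, later corrections at $y$ occur only after stage $n+T$. By (c) and (3), they total at most $e_n$ in frame $n$. If $y$ is not exposed at stage $n$, the vertical clearance over $X\times\{y\}$ is at least $99$, and later corrections total at most $1$.

So in every frame $1\le n\le L_1$, the graph of $b_\alpha$ over $X\times Y$ is at vertical distance at least $e_n$ from all tops. The Lipschitz constant of $b_\alpha$ is bounded in terms of $C_0,\Lambda,L_1$. The bottom uses balls of radius $10$, while $X,Y$ have radius $11$. Together with the lower bound on $e_n$, this gives assertion 2.

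Finally, $b_\alpha$ is within $1/20$ of the $1$-Lipschitz function $b^{(0)}$. So the bottom is at distance at least $1/4\ge\kappa_0$ from $\Sigma^u$. ∎

## 5. One-way dynamics

Fix $\kappa>0$ with $\kappa\le\kappa_0/(8C_P)$ and $(L_1+2)\Lambda^{L_1}\kappa<\kappa_1$. In this section, "near" means "within distance $\kappa$". Lemma 6 gives:

$(*)$ No $\kappa$-pseudo-orbit of $f$ with between $1$ and $L_1$ steps starts near a top and ends near a bottom.

Let $S\ge100/\kappa$ be a constant, to be fixed in §6. In the chart of each piece, define $\Psi$ by (2) with $\sigma=1/S$. Its Lipschitz constant is bounded independently of $k$. Obtain $\widetilde\Psi$ by mollifying $\Psi-z$ at a constant radius much smaller than $\kappa/(1+\operatorname{Lip}\Psi)$.

The maps $(x,y,z)\mapsto(x,y,\widetilde\Psi)$ for different pieces have disjoint supports. Together they define a diffeomorphism $\psi$ of $M$, which moves points by distance at most $11$. Put $\mu=\partial_z\widetilde\Psi\in[1/S,S]$, extended by $1$ elsewhere. The alternatives (I)–(III) give:

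* If $q$ is not near a bottom, then (III) does not occur in the mollification ball. So $\mu(q)\le1$, and $\mu(q)=1/S$ if $q\in O$.
* If $\psi(q)$ is not near a top, then (II) does not occur there. So $\mu(q)\ge1$, and $\mu(q)=S$ if $q\in O$.
* If both conditions hold, call $q$ *quiet*. Then $\psi(q)=q$ and $q\notin O$.

Every point more than $40$ away from $O$ is quiet. Put
$$G=f\circ\psi,\qquad L_2=3L_1.$$

An *attracting string* is either a single point $q$ with $\psi(q)$ near a top, or a $\kappa$-pseudo-orbit of $L_1$ quiet points following a point of $P^-$. A *repelling string* is either a single point near a bottom, or a $\kappa$-pseudo-orbit of $L_1$ quiet points following a point of $P^+$. One-point strings of both kinds exist.

**Proposition 7.** *Every $\kappa$-pseudo-orbit of $G$ has the following properties.*

1. *Any $L_2$ consecutive terms contain an attracting or a repelling string.*
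2. *All terms after an attracting string have $\mu\le1$. Any $L_2$ consecutive such terms either include one with $\mu=1/S$, or follow a point of $P^-$.*
3. *All terms before a repelling string have $\mu\ge1$. Any $L_2$ consecutive such terms either include one with $\mu=S$, or follow a point of $P^+$.*

*Proof.* A term that is not quiet is itself a string. A run of $L_1$ quiet terms is a string by (M4). This proves 1.

We claim that no repelling string lies entirely after an attracting string. Suppose otherwise, and take such a pair with the smallest gap. All terms in the gap are quiet. Let $I$ be the run of quiet terms made of the gap together with those of the two strings that are quiet runs.

If $I$ has fewer than $L_1$ terms, both strings are single points $q_n$ and $q_{n'}$. Then $\psi(q_n),q_{n+1},\dots,q_{n'}$ contradicts $(*)$. Otherwise $I$ follows some $p\in P$ by (M4).

If $p\in P^-$, the repelling string must be a single point $q_{n'}$ near a bottom, coming just after $I$. Apply (M4) and (4) to $I$ followed by $q_{n'}$, which is a $\kappa$-pseudo-orbit of $f$. The $(y,z)$-component of $q_{n'}$ has norm at most $C_P(\chi^{L_1}R_2+\kappa)\le\kappa_0/4$. So $q_{n'}$ is within $\kappa_0/2$ of $\Sigma^u$. This contradicts Lemma 6.

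If $p\in P^+$, the attracting string must be a single point $q_n$, coming just before $I$. Apply (M4) and (4) to $\psi(q_n)$ followed by $I$. They place $\psi(q_n)$ within $\kappa_0/2$ of $\Sigma^s$. This contradicts (5), and the claim is proved.

By the claim, no term after an attracting string is near a bottom. So these terms have $\mu\le1$, with $\mu=1/S$ for those in $O$. Suppose $L_2$ consecutive such terms avoid $O$. They form a $12\Lambda$-pseudo-orbit of $f$, so they follow some $p\in P$. By (4), the middle $L_1$ terms are within $52\Lambda C_P$ of $P$. By (M1) and the choice of $R$, they are more than $40$ away from $O$, and hence quiet. They form a string, which cannot be repelling. So $p\in P^-$, proving 2.

For 3, the claim shows that no term before a repelling string has its $\psi$-image near a top. These terms have $\mu\ge1$, with $\mu=S$ in $O$. If $L_2$ consecutive such terms avoid $O$, their middle third is again a string. It cannot be attracting, so they follow a point of $P^+$. ∎

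## 6. Averaging: proof of the Main Theorem

In this section $|p-q|$ is the ordinary distance in the ambient Euclidean space. Note that $\operatorname{dist}(p,q)\le C|p-q|/\eta$. We may assume $e^\varepsilon<1/\lambda$.

### Admissible maps

Call a sequence of $C^1$ maps $h=h_k:M\to M$ *admissible with multiplier* $\mu_h$ if
$$h(p)-p=O(\eta),\qquad Dh_p=\Delta_p(\mu_h(p))+o(1),$$
where the functions $\mu_h$ lie between two positive constants. For large $k$ such a map is a local diffeomorphism homotopic to the identity, and hence a diffeomorphism.

Compositions, inverses and conjugates by $f$ of admissible maps are admissible, and their multipliers obey the chain rule. For conjugates this holds because $Df_p\Delta_p(t)=\Delta_{fp}(t)Df_p$.

Let $\Pi$ be the nearest-point projection to $M$. Take finitely many admissible $H_n$, and smooth positive functions $w_n$, independent of $k$, with sum $1$. Then $\Pi(\sum w_nH_n)$ is admissible with multiplier $\sum w_n\mu_{H_n}$. Indeed, the derivatives of the weights contribute only $\sum(H_n(p)-p)\,dw_n=O(\eta)$.

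The map $\psi$ is admissible with multiplier $\mu$, because the derivative of its displacement along $E^u\oplus E^s$ is $O(\eta/\delta)+o(1)=o(1)$. Up to $o(\eta)$, the displacement $\psi(p)-p$ is a vector of $E^c_p$ of length at most $10\eta$.

For $n\in\mathbb Z$ put $H_n=f^{-n}G^n$. Then
$$H_{n+1}=(f^{-n}\psi f^n)\circ H_n,\qquad H_n\circ G=f\circ H_{n+1}.\tag{8}$$
So each $H_n$ is admissible. Its multiplier $\mu_n$ is given by $\mu_0=1$ and $\mu_{n+1}(q)=\mu(G^nq)\mu_n(q)$.

### Weights

Put $c^+=e^\varepsilon\max(1,a)$ and $c^-=e^{-\varepsilon}\min(1,a)$. For $n\ge0$ define
$$v_n(p)=\prod_{j=0}^{n-1}\frac a{c^+}(f^jp),\qquad v_{-n}(p)=\prod_{j=1}^{n}\frac{c^-}a(f^{-j}p).$$
Write $a_j(p)=\|Df^j|E^c_p\|$. Directly from the definitions,
$$v_n/a_j\le e^{-\varepsilon|n|}\quad\text{for all }j\text{ between }0\text{ and }n\text{ inclusive},\tag{9}$$
$$v_{n-1}(fp)=v_n(p)\,\frac{c^\pm(p)}{a(p)},\quad\text{with }+\text{ for }n\ge1\text{ and }-\text{ for }n\le0.\tag{10}$$
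Define the continuous functions
$$W=\sum_{n\in\mathbb Z}v_n\ge1,\qquad\theta_0=\frac1W\sum_{n\ge1}v_n,\qquad\bar a=a\,\frac{W\circ f}W,$$
and put $c(\theta,p)=\theta c^+(p)+(1-\theta)c^-(p)$ for $\theta\in[0,1]$. Summing (10) gives $c(\theta_0(p),p)=\bar a(p)$. The function $\bar a$ is the center rate of $f$ after the norm on $E^c$ is multiplied by $W$.

Now choose constants in the following order.

* Let $r$ be a common period of the points of $P$ (take $r=1$ if $P$ is empty). Choose $0<\varepsilon_1\le\varepsilon/4$ with $|\log a_r(p)|\ge4r\varepsilon_1$ on $P$.
* Choose $\theta_1>0$ so that changing $\theta$ by at most $\theta_1$ changes $\log c(\theta,p)$ by at most $\varepsilon_1$.
* Choose $J\ge L_2$ with $\sum_{|n|>J}v_n\le\theta_1$.
* Choose $S\ge100/\kappa$ with $W/(Sv_{\pm J})\le\theta_1$. This fixes $\psi$. Recall that $\kappa$, $L_2$ and $P$ do not depend on $S$.

We will next take $N>J$ large, and finally $k$ large. Write $o_N(1)$ for a quantity with a bound that is independent of $k$ and tends to $0$ as $N\to\infty$.

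For $|n|\le N$, choose smooth positive functions $w_n$ and $w'_n$ with $\sum w_n=\sum w_n'=1$ and
$$w_n(p)=(1+o_N(1))\frac{v_n(p)}{W(p)},\qquad w'_n(p)=(1+o_N(1))\frac{v_{n-1}(fp)}{W(fp)}.$$
Set both equal to zero for $|n|>N$. Define
$$h=\Pi\Big(\sum w_nH_n\Big),\qquad h'=\Pi\Big(\sum w'_nH_n\Big),\qquad g=f\circ h'\circ h^{-1}.$$

### The derivative of $g$

Put
$$\theta(q)=\frac{\sum_{1\le n\le N}v_n(q)\mu_n(q)}{\sum_{|n|\le N}v_n(q)\mu_n(q)}\in[0,1].$$
By (10), $w'_n/w_n=(1+o_N(1))\,c^\pm/\bar a$. So the multiplier of $h'h^{-1}$ at $h(q)$ is
$$\frac{\sum w'_n\mu_n}{\sum w_n\mu_n}(q)=(1+o_N(1))\,\frac{c(\theta(q),q)}{\bar a(q)}.$$
Both $c(\theta,q)$ and $\bar a(q)$ lie in $[c^-(q),c^+(q)]$, and $\log(c^+/c^-)=|\log a|+2\varepsilon$. This proves assertion 3.

Replace $w'_n$ by $(1-t)w_n+tw'_n$. This gives a path of diffeomorphisms $g_t$ from $f$ to $g$. Use the norm in which $E^c$ is weighted by $W$. Then $Dg_t$ is $o(1)$-close to a block diagonal map. Its $E^s$ and $E^u$ blocks are those of $Df$, and its center rate lies in $[c^-,c^+]$ up to a factor $1+o_N(1)$.

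By (1) and $e^\varepsilon<1/\lambda$, the three blocks are uniformly dominated. The cone criterion shows that $g_t\in\mathrm{PH}(M)$, with splitting $o(1)$-close to that of $f$. This proves assertion 2.

For $N$ and then $k$ large, it also shows that the center rate $a_g$ of $g$ in this norm satisfies
$$\big|\log a_g(h(q))-\log c(\theta(q),q)\big|\le\varepsilon_1.\tag{11}$$

### Orbits of $g$ give pseudo-orbits of $G$

Let $\xi_n(p)=H_n(p)-p$. The map $f^{-j}\psi f^j$ moves $p$ by at most $C\eta/a_j(p)+o(\eta)$. By (8) and (9),
$$v_n|\xi_n|\le C|n|e^{-\varepsilon|n|}\eta+o(\eta),$$
where $C$ is independent of $n$. The second identity in (8) and a first-order expansion give
$$h(Gp)-f(h'p)=Df_p\sum_n\big(w_{n-1}(fp)-w'_n(p)\big)\xi_n(p)+o(\eta).$$
Here $\xi_n(p)$ is identified with its projection to $T_pM$. The coefficient of $\xi_n$ is $o_N(1)v_n$ for $-N<n\le N$. It is $O(v_n)$ for $n=-N$ and $n=N+1$, and zero otherwise. Hence
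$$|h(Gp)-g(hp)|\le(o_N(1)+o(1))\,\eta.$$

The multiplier of $h$ is at least $w_0\ge1/(2\max W)$. So, for large $k$, the Lipschitz constant of $h^{-1}$ has a bound independent of $N$. For any $p\in M$, the sequence $q_n=h^{-1}(g^np)$ therefore satisfies
$$|q_{n+1}-Gq_n|\le(o_N(1)+o(1))\,\eta.$$

The maps $G^{\pm1}$ have Lipschitz constants bounded independently of $N$ and $k$, and $J$ is fixed. So we can fix $N$ such that, for large $k$, the sequence $(q_n)$ is a $\kappa$-pseudo-orbit of $G$, and so are the following two sequences for every $n$:
$$\dots,\ q_{n-J-2},\ q_{n-J-1},\ G^{-J}q_n,\ \dots,\ q_n,\ Gq_n,\ G^2q_n,\ \dots\tag{12}$$
$$\dots,\ G^{-2}q_n,\ G^{-1}q_n,\ q_n,\ \dots,\ G^Jq_n,\ q_{n+J+1},\ q_{n+J+2},\ \dots\tag{13}$$

### Hyperbolicity

By Proposition 7, the sequence $(q_n)$ contains an attracting or a repelling string.

**Suppose it contains an attracting string.** Let $q=q_n$, with $n$ so large that the string ends before time $n-J$. Proposition 7 applied to (12) gives $\mu(G^jq)\le1$ for all $j\ge-J$. So $\mu_i(q)\le1$ for $i\ge0$, and $\mu_i(q)\ge1$ for $-J\le i\le0$. Consequently
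$$\theta(q)\le\frac{\sum_{i\ge1}v_i(q)}{\sum_{i\ge-J}v_i(q)}\le\theta_0(q)+\theta_1.$$
By (11), for all large $n$,
$$a_g(g^np)\le e^{2\varepsilon_1}\bar a(q_n).\tag{14}$$

Proposition 7 also leaves two possibilities for the terms $G^{-L_2}q,\dots,G^{-1}q$.

* One of them has $\mu=1/S$. Then $\mu_{-J}(q)\ge S$, so $\theta(q)\le W/(Sv_{-J})\le\theta_1$. Hence $a_g(g^np)\le e^{2\varepsilon_1}c^-(q)\le e^{-\varepsilon_1}$.
* They follow a point of $P^-$. Then $q_n,\dots,q_{n+r-1}$ are $o(1)$-close, in the ordinary distance, to an orbit in $P^-$. The product of $\bar a$ over $r$ steps of that orbit is $a_r\le e^{-4r\varepsilon_1}$. By (14), the product of $a_g$ over $g^np,\dots,g^{n+r-1}p$ is at most $e^{-r\varepsilon_1}$.

So every late time begins a block, of length $1$ or $r$, over which the center contracts by a definite factor. Therefore $E^c_g(p)\subset B^+(p)$.

**Suppose it contains a repelling string.** Let $q=q_n$, with $n$ so negative that the string begins after time $n+J$. Proposition 7 applied to (13) gives $\mu(G^jq)\ge1$ for all $j\le J$. So $\mu_i(q)\le1$ for $i\le0$, and $\mu_i(q)\ge1$ for $0\le i\le J$. Hence
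$$\theta(q)\ge\theta_0(q)-\theta_1,\qquad a_g(g^np)\ge e^{-2\varepsilon_1}\bar a(q_n).$$
There are again two possibilities, now for the terms $q,\dots,G^{L_2-1}q$.

* One of them has $\mu=S$. Then $\mu_J(q)\ge S$, so $\theta(q)\ge1-\theta_1$ and $a_g(g^np)\ge e^{\varepsilon_1}$.
* They follow a point of $P^+$. Then the product of $a_g$ over $g^{n-r+1}p,\dots,g^np$ is at least $e^{r\varepsilon_1}$.

Therefore $E^c_g(p)\subset B^-(p)$.

We always have $E_g^s(p)\subset B^+(p)$ and $E_g^u(p)\subset B^-(p)$. So $T_pM=B^+(p)+B^-(p)$ for every $p$, and $g$ is AS by Mañé's criterion.

Finally, we may choose $p$ so that $q_0$ is a one-point attracting string. Then $E_g^s(p)\oplus E_g^c(p)\subset B^+(p)$, so $p$ lies in the stable set of a basic set of stable dimension $s+1$. Choosing $q_0$ to be a one-point repelling string gives, in the same way, a basic set of unstable dimension $u+1$. This proves assertion 1. ∎

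## 7. Proofs of Theorems 1–3

Theorem 3 is contained in the Main Theorem.

For Theorem 2, suppose all center exponents vanish. Then $\log a$ has integral zero for every invariant probability measure, so $\frac1n\log a_n\to0$ uniformly. Keep the metric on $E^s\oplus E^u$, and multiply the norm on $E^c$ by
$$\exp\Big(\frac1n\sum_{j=0}^{n-1}\log a_j\Big).$$
The new center rate is $a_n^{1/n}$. For large $n$ the new metric is adapted, and its center rate is as close to $1$ as we wish. The maps $\Delta_p(t)$ do not depend on the metric. So assertion 3 of the Main Theorem makes $g$ arbitrarily $C^1$-close to $f$.

Isometric and neutral centers are topologically neutral. This means that for every $\epsilon>0$, all sufficiently short center arcs have all their forward and backward iterates shorter than $\epsilon$. We check that this forces the center exponents to vanish.

If not, then after replacing $f$ by $f^{-1}$ if necessary, some point $p$ satisfies $a_n(p)\le Ce^{-2\beta n}$ for all $n\ge0$, with $\beta>0$. Take a nontrivial center arc $I$ through $p$, so short that $\log a$ oscillates by less than $\beta$ on every iterate of $I$. Then the length of $f^nI$ tends to $0$. Topological neutrality, applied to the arcs $f^nI$ and their $n$-th preimages, forces $I$ to have length $0$. This contradiction completes the proof of Theorem 2.

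The time-one map of an Anosov flow lies in $\mathrm{PH}(M)$. It preserves the generating vector field, which spans $E^c$, so its center exponents vanish. Theorem 1 follows from Theorem 2. ∎
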